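\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rr}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spectra on a prescribed shift]{The inverse spectral problem for Markov
chains on a prescribed shift of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nonnegative matrix; Hadamard power; strong shift equivalence;
Markov chain; zeta function}
\subjclass[2020]{Primary 15B48; Secondary 37B10, 60J10}

\begin{abstract}
Given a mixing shift of finite type $X$, exponents $0<s_1<\dots<s_k$ and real
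matrices $B_1,\dots,B_k$, we determine exactly when there is a primitive matrix
whose zero pattern defines a shift conjugate to $X$ and whose $s_i$th entrywise
power is strong shift equivalent to $B_i$ for every $i$. Outside one degenerate
family, the only constraints are the Perron condition, strict convexity, and an
Euler product over the periodic orbits of $X$. This describes all restrictions
of stochastic zeta functions to finitely many positive exponents. For the single
exponent $1$ the result holds over every dense subring of $\R$. As an
application we find the mixing shifts of finite type which carry a finitely
dependent Markov measure of full support.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a nonnegative square matrix $A$ and $s\in\R$, let $A^{(s)}$ be obtained by
raising each nonzero entry of $A$ to the power $s$. Let $X_A$ be the shift of
finite type (SFT) defined by the zero-one matrix $A^{(0)}$. A \emph{Perron
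value} of a real matrix is a positive, algebraically simple eigenvalue which
exceeds the modulus of every other eigenvalue. We write $|\gamma|$ for the length
of a periodic orbit $\gamma$, and SSE for strong shift equivalent. Our main
result is the following.

\begin{theorem}\label{main}
Let $X$ be a mixing SFT of entropy $h>0$, let $0<s_1<\dots<s_k$, and let
$B_1,\dots,B_k$ be square real matrices. There is a primitive matrix $A$, with
$X_A$ conjugate to $X$ and $A^{(s_i)}$ SSE over $\R$ to $B_i$ for all $i$, if and
only if either the three conditions
\begin{itemize}
\item[(P)] each $B_i$ has a Perron value $\lambda_i$;
\item[(E)] there are numbers $w(\gamma)>0$, one for each periodic orbit of $X$,
such that for every $i$
\begin{equation}\label{euler}
\det(I-tB_i)=\prod_\gamma\bigl(1-w(\gamma)^{s_i}t^{|\gamma|}\bigr)
\end{equation}
as formal power series, and $w(\gamma)^{s_i}<\lambda_i$ when $|\gamma|=1$;
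\item[(C)] the polygon through $(0,h),(s_1,\log\lambda_1),\dots,
(s_k,\log\lambda_k)$ has strictly increasing slopes
\end{itemize}
hold, or else
\begin{itemize}
\item[(D)] there are $c>0$ and a primitive zero-one matrix $A_0$, with $X_{A_0}$
conjugate to $X$, such that each $B_i$ is SSE over $\R$ to $c^{s_i}A_0$.
\end{itemize}
\end{theorem}

For one exponent, (C) is vacuous, and we can also control the ring of entries.
Subrings contain $1$.

\begin{theorem}\label{ring}
Let $\rr$ be a dense subring of $\R$, let $X$ be a mixing SFT of positive
entropy, and let $B$ be a square matrix over $\rr$. Then $B$ is SSE over $\rr$ to
a primitive matrix $A$ with $X_A$ conjugate to $X$ if and only if {\rm(P)} and
{\rm(E)} hold for $k=1$, $s_1=1$, $B_1=B$, with all $w(\gamma)$ in $\rr$.
\end{theorem}

Here is the setting of these results. Strong shift equivalence is reviewed in
Section~\ref{background}. Two matrices are SSE over $\R$ exactly when their Jordan
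forms agree away from the eigenvalue $0$.

Boyle and Handelman \cite{BH91} characterized the nonzero spectra of primitive
real matrices. Their conditions are the existence of a Perron value and
\begin{equation}\label{trace}
\tr B^n\ge0,\qquad \tr B^n>0\implies\tr B^{nj}>0\qquad(n,j\ge1).
\end{equation}
Their Generalized Spectral Conjecture, for a dense subring $\rr$, asserts that a
matrix over $\rr$ meeting these conditions is shift equivalent (weak form) or SSE
(strong form) over $\rr$ to some primitive matrix. The earlier results closest to
ours are these; see also the survey \cite{BSsurvey}.
\begin{itemize}
\item Kim, Ormes and Roush \cite{KOR} characterized the nonzero spectra of
primitive matrices over $\Z$ and $\Q$.
\item Laffey \cite{Laffey} gave a constructive realization over $\R$ in the case
of positive trace.
\item Boyle and Handelman \cite{BH93} realized shift equivalence classes under
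additional assumptions on the spectrum or on the Jordan form.
\item Boyle and Schmieding \cite{BS16} proved that over a dense subring the weak
form of the conjecture implies the strong form.
\end{itemize}
In all of this work the graph of the realizing matrix is free to be whatever the
construction requires, and a single spectrum is prescribed.

A Markov chain carries more data. A primitive stochastic matrix $A$ defines a
fully supported Markov measure on $X_A$. The SFT itself and the spectra of all the
$A^{(s)}$ are invariants of measure preserving conjugacy. The function
$1/\det(I-tA^{(s)})$ is the stochastic zeta function of Parry and Williams
\cite{PW}, and the spectral radius of $A^{(s)}$ is the beta function of Tuncel
\cite{Tuncel}. For these invariants and their realization problems see
\cite{MT,Boyle}. Theorem~\ref{main} solves the realization problem for the SFT
together with any finite set of positive exponents. (If $s_i=\lambda_i=1$ for some
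$i$, a diagonal similarity makes $A$ stochastic without changing $X_A$ or the
class of any $A^{(s)}$.) We know of no earlier characterization for a prescribed
$X$, even for the full $2$-shift and $k=1$, or for two positive exponents, even
with $X$ free.

Conditions (E) and (C) involve $X$ only through its numbers of periodic orbits,
and $B_i$ only through its nonzero spectrum. So outside case (D), the finer
invariants of $X$ and the Jordan structures at the different exponents are
independent of one another. Here is a concrete consequence. A stationary measure
is \emph{finitely dependent} if for some $n$ its coordinates in $(-\infty,0]$ are
independent of those in $[n,\infty)$.

\begin{corollary}\label{findep}
A mixing SFT of positive entropy carries a fully supported, finitely dependent
Markov measure (of some finite order) if and only if it has at least two fixed
points and has a periodic orbit of every length.
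\end{corollary}

If $X$ is left free, the conditions \eqref{trace} suffice over every dense subring
(Remark~\ref{free}). For a prescribed $X$ they do not, and the arithmetic of the
ring enters as well (Example~\ref{obstructions}).

\section{Strong shift equivalence and presentations}\label{background}

Square matrices over a ring $\rr$ are \emph{strong shift equivalent over $\rr$} if
they are joined by a finite chain of moves $UV\to VU$, with $U,V$ rectangular
matrices over $\rr$. A \emph{basic elementary} matrix differs from $I$ in at most
one entry, which is off the diagonal, and an \emph{elementary} matrix is a product
of such matrices. For square matrices over $\rr[t]$ we write $P\sim Q$ if
$U(P\oplus I)V=Q\oplus I$ for some identity blocks and some elementary $U,V$ over
$\rr[t]$.

\begin{theorem}[\cite{BS19}; see also {\cite[Section 3]{BS16}}]\label{bs}
Square matrices $A,B$ over a ring $\rr$ are SSE over $\rr$ if and only if
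$I-tA\sim I-tB$.
\end{theorem}

A \emph{presentation} is a finite directed graph $\Gamma$ in which each edge $e$
has a positive integer length $|e|$. The length of a path is the sum of the
lengths of its edges. Subdivide each $e$ into $|e|$ unit edges, and let $X_\Gamma$
be the resulting edge shift. We say $\Gamma$ \emph{presents} any SFT conjugate to
$X_\Gamma$. A \emph{loop} is a single edge from a vertex to itself, and a
\emph{rose} is a presentation with one vertex and at least one loop.

Suppose each edge also has a weight $\phi(e)>0$ in $\rr\subset\R$. The weight of a
path is the product of the weights of its edges. Put
\[
M_\Gamma^{(s)}(u,v)=\sum_{e:u\to v}\phi(e)^st^{|e|}.
\]
Give the first unit edge of $e$ the weight $\phi(e)$, and give the others weight
$1$. Let $A$ be indexed by the unit edges, with $A(e,e')$ equal to the weight of
$e'$ if $e'$ can follow $e$, and to $0$ otherwise. Then $X_A=X_\Gamma$, and $A$ is
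primitive if $\Gamma$ is strongly connected and $X_\Gamma$ is mixing. One move
$UV\to VU$ takes $A^{(s)}$ to the weighted adjacency matrix of the subdivided
graph. Eliminating the subdividing vertices then gives
\begin{equation}\label{present}
I-tA^{(s)}\sim I-M_\Gamma^{(s)},
\end{equation}
over $\rr[t]$ when $s=1$ and over $\R[t]$ in general. We also use the standard
product formula
\begin{equation}\label{product}
\det\bigl(I-M_\Gamma^{(s)}\bigr)
=\prod_\gamma\bigl(1-\phi(\gamma)^st^{|\gamma|}\bigr),
\end{equation}
where $\gamma$ runs over the periodic orbits of $X_\Gamma$. By logarithmic
differentiation, \eqref{euler} holds modulo $t^N$ if and only if
\begin{equation}\label{ghost}
\tr B_i^n=\sum_{|\gamma|\text{ divides }n}|\gamma|\,w(\gamma)^{s_in/|\gamma|}
\qquad(1\le n<N).
\end{equation}

The next statement combines the Embedding Theorem of Krieger \cite{Krieger} with
the Masking Lemma of Nasu \cite{Nasu}. Both are proved in
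\cite[Sections 10.1--10.2]{LM}, which is also our reference for basic facts about
SFTs.

\begin{theorem}\label{embed}
Let $G$ be a finite directed graph and $X$ a mixing SFT. If the edge shift $X_G$
has smaller entropy than $X$, and for each $n$ has no more orbits of length $n$
than $X$, then $X_G$ embeds in $X$. If $X_G$ embeds in $X$, then $G$ is a subgraph
of a graph whose edge shift is conjugate to $X$.
\end{theorem}

\section{Proof of Theorems \ref{main} and \ref{ring}}

\begin{proof}[Proof of Theorems \ref{main} and \ref{ring}]
Suppose $A$ exists. Each $A^{(s_i)}$ is primitive and has the nonzero spectrum of
$B_i$, so (P) holds. Let $w(\gamma)$ be the product of the entries of $A$ around
$\gamma$. Then \eqref{product} gives \eqref{euler}. Since $h>0$, the matrix $A$ is
not $1\times1$, so each diagonal entry of $A^{(s_i)}$ is less than $\lambda_i$.
This proves (E).

Let $\beta(s)$ be the spectral radius of $A^{(s)}$. The function $\log\beta$ is
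real analytic on $\R$ and convex \cite{Kingman}, and $\log\beta(0)=h$. If (C)
fails, $\log\beta$ is affine on an interval, so $\beta(s)=e^hc^s$ on $\R$ for some
$c>0$. Letting $s\to\pm\infty$ in $w(\gamma)^s\le\beta(s)^{|\gamma|}$ gives
$w(\gamma)=c^{|\gamma|}$ for every $\gamma$. Hence $A$ is diagonally similar to
$cA^{(0)}$, and (D) holds.

Conversely, in case (D) take $A=cA_0$. So assume (P), (E) and (C). We claim that
there are affine functions $\ell_1,\dots,\ell_k$ with
\begin{equation}\label{lines}
\ell_j(0)>0,\qquad \ell_j(s_j)=\log\lambda_j,\qquad
\ell_j(s_i)<\log\lambda_i\quad(i\ne j),
\end{equation}
and with $\ell_j(0)<h$. Consider the line containing the side of the polygon in
(C) whose right endpoint lies over $s_j$. If this line is positive at $0$, we
obtain $\ell_j$ by slightly increasing its slope, keeping its value at $s_j$.

For $j=1$ the value at $0$ is $h$. For $j\ge2$ we must show
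$\lambda_j^{s_{j-1}/s_j}<\lambda_{j-1}$. For a prime $n$, let $m_n$ be the largest
of the numbers $w(\gamma)^{n/|\gamma|}$ with $|\gamma|\in\{1,n\}$. When
$|\gamma|=n$ we have $n\,w(\gamma)^{s_j}\le\tr B_j^n$. Together with the condition
on fixed points, this gives $m_n^{s_j}=o(\lambda_j^n)$. By \eqref{ghost},
\[
\tr B_j^n\le m_n^{s_j-s_{j-1}}\tr B_{j-1}^n .
\]
Thus $\lambda_j^{ns_{j-1}/s_j}=o(\lambda_{j-1}^n)$ along the primes, and the claim
follows.

Choose $h'$ with $\max_j\ell_j(0)<h'<h$. Choose $\sigma\in(0,1)$ with
$w(\gamma)^{s_i}\le\sigma\lambda_i$ for all $i$ and all fixed points $\gamma$. The
number of orbits of length $n$ in $X$ is asymptotic to $e^{hn}/n$. So for large
$N$ the hypotheses of Proposition~\ref{realize} below hold, and the proposition
provides $A$.
\end{proof}

The plan for Proposition~\ref{realize} is as follows. We place weighted roses in a
presentation of $X$ and give all other edges a tiny weight. We then correct one
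diagonal entry by a power series, so that the determinant is exactly the required
one. The resulting analytic matrix is approximated by a polynomial matrix in the
required class. Finally we absorb the error, which may have either sign, by
changing the weights of long paths already present in $X$. We need five lemmas.

The first uses the positive row operations of \cite{KOR,BW}.

\begin{lemma}\label{loops}
Let $\Theta$ be a disjoint union of at least two roses, and suppose $X_\Theta$
embeds in a mixing SFT $X$. Then $X$ has a strongly connected presentation
$\Gamma\supset\Theta$ in which every vertex has at least two loops outside
$\Theta$.
\end{lemma}

\begin{proof}
By Theorem~\ref{embed}, $X$ is presented by a graph containing the subdivision of
$\Theta$. Here, and after each round below, we discard the vertices and edges which
lie on no bi-infinite path. Since $X$ is irreducible, what remains is strongly
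connected.

To \emph{expand} an edge $e:u\to v$ with $u\ne v$ is to replace it by edges $ee'$
of length $|e|+|e'|$, one for each edge $e'$ leaving $v$. Grouping each occurrence
of $e$ with the next edge is a local, length preserving bijection of bi-infinite
paths. So the new graph still presents $X$. Given finitely many first return paths
at $u$, we can turn them all into loops by expanding their nonempty proper
prefixes in order of length. Such a round changes no edge leaving another vertex,
destroys no loop, and adds no vertex.

Perform one round at the center of each rose, turning its subdivided petals into
loops. The graph now contains $\Theta$. Each vertex $u$ has infinitely many first
return paths, because some other vertex has a loop. So one further round at each
surviving vertex creates two new loops there.
\end{proof}

Suppose two different loops $a_u,b_u$ are distinguished at each vertex $u$ of
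$\Gamma$. Call a path \emph{special} if it has the form $a_upb_v$, where $p$
contains no distinguished loop. Two occurrences of special paths cannot overlap.
The next lemma is a matrix form of the nonoverlapping case of the cluster method of
Goulden and Jackson \cite{GJ}.

\begin{lemma}\label{surgery}
Let $\Gamma$ be a strongly connected presentation of $X$, with weights $\phi$ in
$\rr$ and with distinguished loops. Let $\mathcal P$ be a finite set of special
paths, and let $0<\phi'(\pi)\in\rr$ for $\pi\in\mathcal P$. Put
\[
E^{(s)}(u,v)=\sum_{\pi\in\mathcal P,\ \pi:u\to v}
\bigl(\phi'(\pi)^s-\phi(\pi)^s\bigr)t^{|\pi|}.
\]
Then $X$ has a strongly connected presentation $\Gamma'$, with weights in $\rr$,
such that
\[
I-M_{\Gamma'}^{(s)}\sim I-M_\Gamma^{(s)}-E^{(s)},
\]
over $\rr[t]$ for $s=1$ and over $\R[t]$ for every $s$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the vertex set of $\Gamma$, and let $T$ be the set of nonempty
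proper prefixes of paths in $\mathcal P$. The vertex set of $\Gamma'$ is
$\mathcal V\sqcup T$. For a path $x$ let $\tau(x)$ be its terminal vertex, and for
$x\in T$ put $c(x)=\phi(x)$. For $x\in\mathcal V$ put $\tau(x)=x$ and $c(x)=1$.

For each vertex $x$ of $\Gamma'$ and each edge $e$ of $\Gamma$ leaving $\tau(x)$,
there is one edge of $\Gamma'$ with label $e$ and length $|e|$. It goes from $x$
\begin{enumerate}
\item to $xe$, with weight $1$, if $x\in T$ and $xe\in T$;
\item to $e$, with weight $c(x)$, if $e\in T$;
\item to $\tau(e)$, with weight $\phi'(xe)$, if $x\in T$ and $xe\in\mathcal P$;
\item to $\tau(e)$, with weight $c(x)\phi(e)$, otherwise.
\end{enumerate}
These cases are exclusive, by the definition of a special path. After a
sufficiently long sequence of labels, the current vertex is the unique suffix of
that sequence which lies in $T$, if there is one, and is its terminal vertex if
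not. So the labeling defines a conjugacy $X_{\Gamma'}\to X_\Gamma$. From any vertex
we can reach $u\in\mathcal V$ by a path whose last label is $b_u$, and every
element of $T$ can be reached from $\mathcal V$. Thus $\Gamma'$ is strongly
connected.

We compute for $s=1$; for other $s$, raise every weight to the power $s$. Let $[x]$
denote the standard row vector indexed by $x$. In $I-M^{(1)}_{\Gamma'}$, for each
$x\in T$, subtract $c(x)$ times row $\tau(x)$ from row $x$. Row $x$ becomes
\begin{multline*}
[x]-c(x)[\tau(x)]-\sum_{e:\,xe\in T}t^{|e|}\bigl([xe]-c(xe)[\tau(xe)]\bigr)\\
-\sum_{e:\,xe\in\mathcal P}t^{|e|}\bigl(\phi'(xe)-\phi(xe)\bigr)[\tau(e)].
\end{multline*}
Next, for each $x\in T$, add $c(x)$ times column $x$ to column $\tau(x)$. This
replaces each vector $[x]-c(x)[\tau(x)]$ by $[x]$. It turns row $u\in\mathcal V$
into row $u$ of $I-M_\Gamma^{(1)}$, with the additional term $-t^{|a_u|}[a_u]$ if
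$a_u\in T$.

The $T\times T$ block is now unitriangular. Clearing with it, and reducing it to
$I$, leaves the Schur complement $I-M_\Gamma^{(1)}-E^{(1)}$.
\end{proof}

For $r>0$ let $\mathcal A_r$ be the ring of real power series with radius of
convergence greater than $r$. Give it the submultiplicative norm
$\|\sum a_nt^n\|_r=\sum|a_n|r^n$. The norm of a matrix is the largest norm of an
entry. The next lemma combines the familiar factorization of matrices connected to
$I$ over a Banach algebra \cite[\S7]{Milnor} with the approximation of elementary
matrices over a dense subring used in \cite{BS16}.

\begin{lemma}\label{runge}
Let $\rr$ be dense in $\R$ and let $m\ge2$. Let $P,Q$ be $m\times m$ matrices over
$\mathcal A_r\cap\rr[[t]]$ with $P(0)=Q(0)=I$. Suppose $\det P=\det Q$, and that
the only zero of this function in $|t|\le r$ is a simple zero $t_0>0$. Then for all
$\epsilon>0$ and $n\ge1$ there are elementary $U,V$ over $\rr[t]$ with
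\[
UQV\equiv P\pmod{t^n},\qquad\|UQV-P\|_r<\epsilon .
\]
\end{lemma}

\begin{proof}
We start with an observation. Let $W$ be a matrix near $I$, over $\mathcal A_r$ or
over $\R[t]/(t^n)$, with $W(0)=I$ and $\det W=1$. Gaussian elimination with
diagonal pivots reduces $W$ to a diagonal matrix, since the pivots are near $1$ and
hence invertible. The diagonal matrix is factored by repeated use of
\[
\operatorname{diag}(y,y^{-1})
=e_{12}(y)\,e_{21}(-y^{-1})\,e_{12}(y)\,e_{12}(-1)\,e_{21}(1)\,e_{12}(-1),
\]
where $e_{ij}(y)$ is basic elementary with $(i,j)$ entry $y$. This writes $W$ as a
product of basic elementary matrices in a fixed pattern. Their entries depend
continuously on $W$ and have constant terms in $\{0,\pm1\}$. They have coefficients
in $\rr$ if $W$ does, and they are constants if $W=I$.

Both $P(t_0)$ and $Q(t_0)$ have rank $m-1$. Choose an elementary real matrix taking
$\ker P(t_0)$ to $\ker Q(t_0)$. Multiply the off-diagonal entry of each of its
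basic factors by $t/t_0$, and call the product $V_0$. At $t_0$ the columns of the
adjugate of $QV_0$ lie in $\ker P(t_0)$. Hence
\[
U_0=P(QV_0)^{-1}=P\operatorname{adj}(QV_0)/\det Q
\]
has entries in $\mathcal A_r$. Also $U_0(0)=I$ and $\det U_0=1$. The matrices
$U_0(\theta t)$, $0\le\theta\le1$, form a norm continuous path from $I$ to $U_0$,
and their inverses also vary continuously. So $U_0$ is a telescoping product of
matrices to which the observation applies.

In the basic factors of $U_0$ and $V_0$, approximate each entry in norm by a
polynomial over $\rr$ with the same constant term. We get elementary $U_1,V$ over
$\rr[t]$ such that $P_1=U_1QV$ is as close to $P$ as we wish, with $P_1(0)=I$ and
$\det P_1=\det P$.

Now $W=PP_1^{-1}\bmod t^n$ is a matrix over $\rr[t]/(t^n)$ with determinant $1$,
and $W\to I$ as $P_1\to P$. Factor $W$ by the observation, and lift the entries of
the factors to polynomials of degree less than $n$. The product $U_2$ of the lifts
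is elementary over $\rr[t]$, has bounded degree, and tends to $I$. Since
$U_2P_1\equiv P\pmod{t^n}$, we may take $U=U_2U_1$.
\end{proof}

Next we split off the Perron value, leaving a product with positive weights.
Factorizations into terms $1-t^n$ play a related role over $\Z$ in \cite{KOR}. For
$N\ge4$ put
\begin{equation}\label{f}
\kappa=N^{-3},\qquad\mu=1-\kappa,\qquad
f(t)=\frac{\kappa t^N}{1-\mu t}=\sum_{n\ge N}f_nt^n .
\end{equation}

\begin{lemma}\label{factor}
Let $B$ be a real matrix with Perron value $1$, and let $0<\sigma<1$. The following
holds for all $N$ exceeding a bound which depends only on $B$ and $\sigma$. Suppose
a finite family of lengths $|\gamma|<N$ and numbers $v(\gamma)>0$ satisfies
\[
\det(I-tB)\equiv\prod_\gamma\bigl(1-v(\gamma)t^{|\gamma|}\bigr)\pmod{t^N},
\]
with $v(\gamma)\le\sigma$ when $|\gamma|=1$. Define $x_n$ for $n\ge N$ by the
formal identity
\begin{equation}\label{split}
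\det(I-tB)=(1-f)\prod_\gamma\bigl(1-v(\gamma)t^{|\gamma|}\bigr)
\prod_{n\ge N}(1-x_nt^n).
\end{equation}
Then $\mu^n/(2n)\le x_n\le2\mu^n/n$. Moreover, in the disc $|t|\le1/\mu$, no factor
of either product vanishes, and the only zero of $\det(I-tB)$ is the simple zero
$1$.
\end{lemma}

\begin{proof}
Put $\tau_n=\tr B^n$ and $C=\sup_n\tau_n$. Choose $J$ with $\tau_n\le3/2$ for
$n\ge J$, and assume $N>J^2$. By \eqref{ghost} we have $2v(\gamma)^J\le3/2$ when
$2\le|\gamma|<J$, and $2v(\gamma)\le3/2$ when $|\gamma|\ge\max(2,J)$. So every
$v(\gamma)$ is at most $\sigma_1=\max(\sigma,(3/4)^{1/J})<1$. Also
$d\sum_{|\gamma|=d}v(\gamma)\le C$. As $\mu^N\to1$, we may assume
$\mu^N\ge\sigma_1^{1/2}$.

We have $1-f=(1-t)g/(1-\mu t)$, where $g=1+\kappa(t+\dots+t^{N-1})$. Write
$\log g=\sum g_nt^n$. Logarithmic differentiation of \eqref{split} gives, for
$n\ge N$,
\[
nx_n=\mu^n+(\tau_n-1)+ng_n-Y_n-Z_n,
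\]
where
\[
Y_n=\sum_{|\gamma|\text{ divides }n}|\gamma|v(\gamma)^{n/|\gamma|},\qquad
Z_n=\sum_{d\mid n,\ N\le d<n}d\,x_d^{n/d}.
\]
We argue by induction on $n$. It is enough to show that for large $N$ each of the
four error terms is at most $\mu^n/8$ in modulus, for all $n\ge N$.
\begin{enumerate}
\item The sequence $\tau_n-1$ decays at a fixed exponential rate, while
$\mu\to1$.
\item On $|t|\le1+1/N$ we have $|g-1|\le3N^{-2}$. So Cauchy's estimate gives
$|g_n|\le6N^{-2}(1+1/N)^{-n}$. Since $\mu(1+1/N)\ge1+1/(2N)$, it follows that
$n|g_n|\mu^{-n}\le12/N$.
\item Group the terms of $Y_n$ by $j=n/|\gamma|\ge2$. In such a term
$v(\gamma)\le Cj/N$ and $\mu^{-n}\le\sigma_1^{-j/2}$. Hence
\[
Y_n\mu^{-n}\le C\sum_{j\ge2}\sigma_1^{-j/2}\min(\sigma_1,Cj/N)^{j-1}.
\]
This tends to $0$ as $N\to\infty$, by dominated convergence.
\item By the inductive hypothesis,
$0\le Z_n\mu^{-n}\le2\sum_{j\ge2}(2/N)^{j-1}\le8/N$.
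\end{enumerate}
This proves the bounds on $x_n$. In the disc, $|x_nt^n|\le2/n<1$ and
$|v(\gamma)t^{|\gamma|}|\le\sigma_1^{1/2}<1$. The last assertion holds because
$1/\mu\to1$.
\end{proof}

From now on $\rr$ is dense, and we are in one of two cases. In the \emph{real
case}, $\rr=\R$. In the \emph{ring case}, $k=1$ and $s_1=1$. We fix matrices $B_i$
over $\rr$ with Perron values $\lambda_i$, and affine functions $\ell_j$ satisfying
\eqref{lines}. Put
\[
L=2^{s_k/s_1},\qquad\eta=\frac1{8kL},\qquad
q_{j,n}=\lceil e^{n\ell_j(0)}\rceil .
\]
Call a nonnegative $k\times k$ matrix $S$ \emph{dominant} if $S_{ii}>0$ and
$S_{ij}\le\eta S_{ii}$ for all $i$ and all $j\ne i$. An \emph{$n$-bundle} is a set
of loops of length $n$ at one vertex, divided into colors $1,\dots,k$, with
$q_{j,n}$ loops of color $j$. Color $j$ will be used to control the exponent $s_j$.

\begin{lemma}\label{moments}\leavevmode
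\begin{enumerate}
\item If $S$ is dominant and $|z_i-S_{ii}|\le S_{ii}/4$ for all $i$, then there are
$c_j>0$ with $1/2\le c_j^{s_j}\le2$ and $\sum_jS_{ij}c_j^{s_i}=z_i$ for all $i$.
\item There is $\epsilon>0$ such that the following holds for all large $n$. Let
$z_1,\dots,z_k\in\rr$ satisfy $e^{-\epsilon n}\le z_i\lambda_i^{-n}\le1$. Then an
$n$-bundle has positive weights $\phi$ in $\rr$ such that the matrix
$S_{ij}=\sum_{e\text{ of color }j}\phi(e)^{s_i}$ is dominant, $\sum_jS_{ij}=z_i$,
and $\phi(e)^{s_j}\ge z_j/(2q_{j,n})$ for every $e$ of color $j$.
\end{enumerate}
\end{lemma}

In the situation of (2) we say that the bundle \emph{realizes} $(z_i)$. Note that
then $S_{ii}\ge z_i/2$.

\begin{proof}
(1) The map
\[
(y_i)\longmapsto\Bigl(\frac{z_i}{S_{ii}}
-\sum_{j\ne i}\frac{S_{ij}}{S_{ii}}\,y_j^{s_i/s_j}\Bigr)
\]
sends $[1/2,2]^k$ into $[5/8,5/4]^k$. Take a fixed point, by Brouwer's theorem, and
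put $c_j=y_j^{1/s_j}$.

(2) In the ring case, use density to write $z_1$ as a sum of $q_{1,n}$ nearly equal
elements of $\rr$. In the real case, first give each loop of color $j$ the weight
$(z_j/q_{j,n})^{1/s_j}$. Then $S_{ii}=z_i$, and since $\ell_j$ is affine,
\[
\log S_{ij}=n\ell_j(s_i)+O(\epsilon n+1).
\]
The implied constant depends only on the exponents. By \eqref{lines}, for small
$\epsilon$ and large $n$ we have $S_{ij}\le\eta S_{ii}/(2L)$ when $j\ne i$. Now
multiply the weights of color $j$ by the number $c_j$ from (1). This multiplies
each entry of $S$ by at most $L$, and each diagonal entry by at least $1/2$.
\end{proof}

\begin{proposition}\label{realize}
Let $0<\sigma<1$ and $h'>\max_j\ell_j(0)$. There is $N_0$ such that the following
holds for every $N\ge N_0$. Let $X$ be a mixing SFT such that
\begin{enumerate}
\item $X$ has entropy greater than $h'$, and has at least $(n+1)e^{h'n}$ orbits of
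length $n$ for each $n\ge N$;
\item there are positive $w(\gamma)\in\rr$, for the orbits of $X$ with
$|\gamma|<N$, which for every $i$ satisfy \eqref{euler} modulo $t^N$, with
$w(\gamma)^{s_i}\le\sigma\lambda_i$ when $|\gamma|=1$.
\end{enumerate}
Then there is a primitive $A$ over $\rr$, with $X_A$ conjugate to $X$, such that
$A^{(s_i)}$ is SSE over $\rr$ to $B_i$ for every $i$.
\end{proposition}

\begin{proof}
We use the notation \eqref{f}. Choose $N_0$ so that for $N\ge N_0$,
Lemma~\ref{factor} applies to each $B_i/\lambda_i$, Lemma~\ref{moments}(2) applies
to every $n\ge N$, and
\begin{equation}\label{largeN}
e^{-\epsilon n}\le\frac{\mu^n}{2n^3}\quad(n\ge N),\qquad
\sum_{n\ge N}\sum_jq_{j,n}e^{-h'n}\le1 .
\end{equation}
Let $x_{i,n}$ be given by Lemma~\ref{factor} for $B_i/\lambda_i$ and
$v_i(\gamma)=w(\gamma)^{s_i}\lambda_i^{-|\gamma|}$. By \eqref{largeN}, for $n\ge N$
an $n$-bundle can realize any $(z_i)$ over $\rr$ for which each
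$z_i\lambda_i^{-n}$ lies in $[f_n/2,2f_n]$ or in $[x_{i,n},2x_{i,n}]$. A hat on a
series or matrix with subscript $i$ will mean that $t$ is replaced by
$t/\lambda_i$.

\medskip\noindent\emph{Step 1: constants.}
Since $f(t)\to\infty$ as $t\uparrow1/\mu$, there are $\rho\in(1,1/\mu)$ and $K_0>N$
such that the polynomial
\[
p(t)=\frac14\sum_{n=N}^{K_0}f_nt^n
\]
has $p(\rho)>1$. It contains the powers $t^N$ and $t^{N+1}$. So by the renewal
theorem there is $m_0\ge1$ such that
\begin{equation}\label{renewal}
\text{the coefficient of $t^m$ in }\frac1{1-p}\text{ is at least }\rho^{-m}
\qquad(m\ge m_0).
\end{equation}

Consider bundles of lengths $n=K_0+1$ and $n=K_0+2$ which realize vectors with
$z_i\ge f_n\lambda_i^n/2$. Lemma~\ref{moments}(2) bounds their weights below. So
there is $c_0>0$, independent of these vectors, such that
\begin{equation}\label{markers}
\bigl(\phi(a)\phi(b)\bigr)^{s_i}\ge c_0\lambda_i^{2K_0+3}
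\end{equation}
for all $i$, all $a$ in the first bundle and all $b$ in the second.

Choose $K\ge m_0+2K_0+3$ with $\sum_{n>K}f_n\rho^n<c_0/32$. Call a series
$F=\sum F_nt^n$ \emph{close} if
\[
f_n/2<F_n<2f_n\quad(N\le n\le K),\qquad\sum_{n>K}|F_n|\rho^n<c_0/16 .
\]
The close series form an open neighborhood of $f$ in $\mathcal A_\rho$.

For $K'\ge N$ put
\[
\Pi_i=\prod_{|\gamma|<N}\bigl(1-v_i(\gamma)t^{|\gamma|}\bigr)
\prod_{n=N}^{K'}(1-x_{i,n}t^n).
\]
By \eqref{split},
\begin{equation}\label{limit}
1-\frac{\det(I-tB_i/\lambda_i)}{\Pi_i}=1-(1-f)\prod_{n>K'}(1-x_{i,n}t^n).
\end{equation}
As $\sum_nx_{i,n}\rho^n<\infty$, this tends to $f$ in norm as $K'\to\infty$. Fix
$K'$ so that \eqref{limit} is close for every $i$, and so that $K'-N$ exceeds the
size of every $B_i$.

\medskip\noindent\emph{Step 2: a presentation of $X$.}
Let $\Theta$ be the disjoint union of
\begin{itemize}
\item a \emph{main rose}, with vertex $o$, having one $n$-bundle for each
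$n\in[N,K]$;
\item for each $n\in[N,K']$, a \emph{side rose} consisting of one $n$-bundle;
\item for each orbit $\gamma$ of $X$ with $|\gamma|<N$, a rose consisting of one
\emph{short loop} of length $|\gamma|$.
\end{itemize}
By \eqref{largeN} and induction on $n$, the main rose and each side rose have at
most $e^{h'n}$ paths of length $n$. So $X_\Theta$ has entropy at most $h'$. It has
at most $(n+1)e^{h'n}$ orbits of each length $n\ge N$, and exactly as many orbits
as $X$ of each length $n<N$. By Theorem~\ref{embed} it embeds in $X$. Let
$\Gamma\supset\Theta$ be the presentation of $X$ given by Lemma~\ref{loops}.
Counting orbits shows that the short loops account for all orbits of $X_\Gamma$ of
length less than $N$.

Let $a_o,b_o$ be loops of the main rose of lengths $K_0+1$ and $K_0+2$. At each
other vertex $u$ choose two loops $a_u,b_u$ outside $\Theta$.

\medskip\noindent\emph{Step 3: matching the determinants.}
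Let $\delta\in\rr\cap(0,1)$. Give every edge outside $\Theta$ the weight $\delta$,
and give the short loops the weights $w(\gamma)$. In the real case let the side
rose of length $n$ realize $(x_{i,n}\lambda_i^n)_i$. In the ring case let it
realize an element of $\rr$ between $x_{1,n}\lambda_1^n$ and
$(1+\delta)x_{1,n}\lambda_1^n$.

Let $M_i$ be the matrix $M^{(s_i)}$ of $\Gamma$ with the loops of the main rose
omitted. Let $\Delta_i$ be the principal minor of $I-M_i$ obtained by deleting $o$,
and let $\Omega$ be the matrix whose only nonzero entry is a $1$ at $(o,o)$. Put
\[
F_i=\frac{\det(I-M_i)-\det(I-tB_i)}{\Delta_i}=\sum_nF_{i,n}t^n .
\]
Then $F_i\in\rr[[t]]$, because $\Delta_i(0)=1$, and
\begin{equation}\label{samedet}
\det(I-M_i-F_i\Omega)=\det(I-tB_i).
\end{equation}
By \eqref{product}, hypothesis (2) and the orbit count in Step 2, we have
$F_i\equiv0\pmod{t^N}$.

As $\delta\to0$, the matrix $M_i$ tends to a diagonal matrix; here we use $s_i>0$.
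The polynomials $\det(I-\hat M_i)$ and $\hat\Delta_i$ have bounded degree and both
tend to $\Pi_i$, which has no zero in $|t|\le1/\mu$. Hence $\hat F_i$ tends to
\eqref{limit} uniformly on that disc, and therefore in $\mathcal A_\rho$. Fix
$\delta$ so that every $\hat F_i$ lies in $\mathcal A_\rho$ and is close.

For $N\le n\le K$, let the $n$-bundle of the main rose realize $(F_{i,n})_i$. All
edges of $\Gamma$ now have positive weights in $\rr$. With
$H_i=\sum_{n>K}F_{i,n}t^n$, the matrix in \eqref{samedet} is
\[
P_i=I-M_\Gamma^{(s_i)}-H_i\Omega,\qquad\text{where }\|\hat H_i\|_\rho<c_0/16 .
\]

\medskip\noindent\emph{Step 4: paths available for corrections.}
For each vertex $u$ choose shortest paths $\alpha_u:u\to o$ and $\beta_u:o\to u$.
They contain no loops, and they are empty if $u=o$. Let $\mathcal P_j(u,v,n)$ be
the set of paths of length $n$ of the form
\[
a_u\,\alpha_u\,y\,\beta_v\,b_v,
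\]
where $y$ is a nonempty concatenation of loops of the main rose, each of color $j$
and of length at most $K_0$. These paths are special, and the sets
$\mathcal P_j(u,v,n)$ are pairwise disjoint. For fixed $(u,v,n)$ put
\[
S_{ij}=\sum_{\pi\in\mathcal P_j(u,v,n)}\phi(\pi)^{s_i}.
\]

Group the paths by the sequence of lengths of the loops in $y$. The matrix of each
bundle is dominant and $y$ is nonempty, so $S_{ij}\le\eta S_{ii}$ for $j\ne i$. At
the exponent $s_i$, the loops of color $i$ and length $m$ have total weight at
least $F_{i,m}/2\ge f_m\lambda_i^m/4$. So \eqref{renewal} gives $c_1>0$ and $m_1>K$
such that
\begin{equation}\label{slackall}
S_{ii}\ge c_1(\lambda_i/\rho)^n\qquad\text{for all $u,v,i$ and all }n\ge m_1 .
\end{equation}
By \eqref{renewal}, \eqref{markers} and the choice of $K$, we also have
\begin{equation}\label{slacko}
S_{ii}\ge c_0(\lambda_i/\rho)^n\qquad\text{for $u=v=o$, all $i$ and all }n>K .
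\end{equation}
The constant $c_1$ depends on $\Gamma$ and $\delta$. This is harmless, because the
error it must absorb has not yet been chosen.

\medskip\noindent\emph{Step 5: conclusion.}
Pad $B_i$ with zero rows and columns to the size of $P_i$. By \eqref{samedet} and
Lemma~\ref{factor}, Lemma~\ref{runge} applies to $P_i$ and $I-tB_i$ with
$r=\rho/\lambda_i$. We obtain elementary $U_i,V_i$ over $\rr[t]$ such that
$U_i(I-tB_i)V_i=P_i-R_i$, where
\[
R_i\equiv0\pmod{t^{m_1}},\qquad\|\hat R_i\|_\rho<\min(c_0/16,\,c_1/8).
\]
Put $E_i=H_i\Omega+R_i$. Then
\begin{equation}\label{final}
U_i(I-tB_i)V_i=I-M_\Gamma^{(s_i)}-E_i ,
\end{equation}
and in particular $E_i$ is a \emph{polynomial} matrix over $\rr$.

Consider one of the finitely many triples $(u,v,n)$ for which the coefficient $e_i$
of $t^n$ in $E_i(u,v)$ is nonzero for some $i$. If $u=v=o$, then $n>K$ and
$|e_i|\le(c_0/8)(\lambda_i/\rho)^n$ for all $i$. Otherwise $n\ge m_1$ and
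$|e_i|\le(c_1/8)(\lambda_i/\rho)^n$ for all $i$. By \eqref{slacko} or
\eqref{slackall}, the matrix $S$ is dominant and $|e_i|\le S_{ii}/8$. So the
numbers $z_i=e_i+\sum_jS_{ij}$ satisfy $|z_i-S_{ii}|\le S_{ii}/4$.

In the real case, take $c_j$ from Lemma~\ref{moments}(1) and put
$\phi'(\pi)=c_j\phi(\pi)$ on $\mathcal P_j(u,v,n)$. In the ring case $z_1$ is a
positive element of $\rr$, and we choose positive $\phi'(\pi)\in\rr$ on
$\mathcal P_1(u,v,n)$ with sum $z_1$. In both cases
\[
\sum_j\sum_{\pi\in\mathcal P_j(u,v,n)}
\bigl(\phi'(\pi)^{s_i}-\phi(\pi)^{s_i}\bigr)=e_i\qquad(1\le i\le k).
\]

Apply Lemma~\ref{surgery} to all these paths at once. By \eqref{final}, the
resulting presentation $\Gamma'$ of $X$ has $I-M_{\Gamma'}^{(s_i)}\sim I-tB_i$ for
every $i$. Now \eqref{present} and Theorem~\ref{bs} give the required $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{findep}]
A fully supported Markov measure on $X$ is the image, under a conjugacy $X_A\to X$,
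of the stationary chain of a primitive stochastic matrix $A$. Finite dependence is
preserved by conjugacy. For the chain it means that some power of $A$ has rank one,
that is, $\det(I-tA)=1-t$. By Theorem~\ref{ring} with $\rr=\R$ and $B=(1)$, such a
measure exists if and only if there are positive weights, less than $1$ on fixed
points, with
\begin{equation}\label{one}
\sum_{|\gamma|\text{ divides }n}|\gamma|\,w(\gamma)^{n/|\gamma|}=1\qquad(n\ge1).
\end{equation}
The equation for $n=1$ has such a solution exactly when there are at least two
fixed points.

Let $n\ge2$, and suppose the equations below $n$ hold. Let $\gamma_0$ be a fixed
point of largest weight, say $p<1$. Every other orbit of length less than $n$ has
weight at most $1/2$. For a proper divisor $d=n/j$, the orbits of length $d$ other
than $\gamma_0$ therefore contribute at most
\[
2^{1-j}(1-p^d)\le2^{1-j}(1-p^n)
\]
to the sum in \eqref{one}. There are finitely many $j\ge2$, so the orbits of length
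less than $n$, including $\gamma_0$, contribute less than $1$ in all. Thus the
equation for $n$ can be solved in positive weights exactly when $X$ has an orbit of
length $n$.
\end{proof}

\begin{example}\label{obstructions}
Let $X$ have exactly two fixed points, with weights $a$ and $b$. Condition (E)
gives $\tr B=a+b<2\lambda$. So $B=\operatorname{diag}(2,1,1)$, which is similar to
a positive matrix, is not realized on the full $2$-shift. If in addition $X$ has no
orbit of length $2$, then
\[
2\tr B^2-(\tr B)^2=(a-b)^2 .
\]
A realization over $\rr$ on this $X$ forces the left side to be a square in $\rr$.
\end{example}

\begin{remark}\label{free}
The number $N_0$ in Proposition~\ref{realize} does not depend on $X$, so $X$ may be
chosen last. Let $B$, over a dense subring $\rr$, have a Perron value $\lambda$ and
satisfy \eqref{trace}. Take $\ell_1(0)=1$, $h'=2$, $\sigma=1/2$ and $N=N_0$.

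We choose orbits of lengths $n=1,\dots,N-1$ in turn, with all weights below a small
$\epsilon_0<\lambda/2$. Equation \eqref{euler} prescribes a total weight
$T_n\in\rr$ for length $n$. By \eqref{ghost}, $nT_n=\tr B^n-O(\epsilon_0)$. If
$\tr B^n>0$, then $T_n>0$ for small $\epsilon_0$, and we split $T_n$ into small
positive elements of $\rr$. If $\tr B^n=0$, then by \eqref{trace} no chosen length
divides $n$, so $T_n=0$ and we choose no orbit.

Present each chosen orbit by a loop at its own vertex. Join these vertices in both
directions to one further vertex by edges of length $N$. At that vertex put $2m$
loops of each length $N,\dots,2N-1$. The SFT so presented is mixing, and its orbits
of length less than $N$ are the chosen ones. It has at least
$m^{\lfloor n/N\rfloor}$ orbits of each length $n\ge N$: reserve half of the loops
for the first place in a concatenation and half for the other places. For large $m$
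the proposition applies. So $B$ is SSE over $\rr$ to a primitive matrix, as the
strong Generalized Spectral Conjecture predicts for dense subrings.
\end{remark}

\section{Reflections on the realization problem for Markov chains}

How much of the stochastic zeta function can be prescribed?

Theorem~\ref{main} answers this for any finite set of positive exponents. It does
not characterize the function for all exponents at once, and it does not
characterize beta functions. Knowing \eqref{euler} for every $s$ determines the
multiset of weights of the orbits of each length, whereas our proof depends on the
freedom to alter the weights of long orbits. Over Laurent polynomial rings there are
also the constraints coming from faces of the weight-per-symbol polytope \cite{MT}.

The small weight $\delta$ in Step 3 is responsible for two further limits. We have
not treated positive and negative exponents together, and Theorem~\ref{ring} says
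nothing about $\rr=\Z$. We also give no useful bound on the size of $A$.

Finally, (E) is an infinite system of equations. Proposition~\ref{realize} reduces
it to a finite one once a gap between the Perron values and the weights of the
fixed points is specified. Over $\Q$ the finite system can be a Diophantine problem,
as Example~\ref{obstructions} shows. We do not know whether it is decidable, given
$X$ and a rational matrix $B$, that $B$ has a rational realization on $X$.

\end{document}
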